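# Porosity of irrationally indifferent attractors of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial of any degree with an irrationally indifferent fixed point of any rotation number. We construct an invariant continuum that contains the fixed point, its Siegel disk and a critical point. Its intersection with the Julia set is non-uniformly porous at every point other than a Cremer fixed point, with a constant depending only on the degree. In particular, the boundary of every polynomial Siegel disk has zero area.

## 1. Introduction

A set $E\subset\mathbb C$ is *$\lambda$-porous at $z$* if there are arbitrarily small $r$ such that $D(z,r)$ contains a disk of radius $\lambda r$ disjoint from $E$. Such a point is not a density point of $E$.

**Known results.** Let $P_\theta(z)=e^{2\pi i\theta}z+z^2$.

- Cheraghi [C1] proved that for non-Brjuno $\theta$ of sufficiently high type, the post-critical set of $P_\theta$ is porous at every point other than $0$. He obtained zero area for Brjuno numbers of high type in [C2]. Both results also hold in the Inou–Shishikura class.
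- Petersen and Zakeri [PZ] proved zero area for almost every $\theta$.
- The best result so far is due to Lim [L]: the post-critical set of $P_\theta$ has zero area for every $\theta$. His proof gives porosity at *almost every* point, and he notes that it generalizes to $z^d+c$.
- For general polynomials, zero area was known, as far as I am aware, only under arithmetic restrictions such as bounded type [Zh]. Even the existence of a *Mother Hedgehog* is stated as a conjecture in [DLZ, Conjecture II]. This is a full continuum, containing the fixed point and a critical point, on which $f$ is a self-homeomorphism. It is known to exist for quadratic polynomials [DL] and for limits of Zakeri polynomials, defined below [DLZ].

**Theorem.** *For every $d\ge2$ there is $\lambda=\lambda(d)>0$ with the following property. Let $f$ be a polynomial of degree $d$ with $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$, where $\theta$ is any irrational number, with convergents $p_m/q_m$. Let $J$ be the Julia set of $f$. There is a continuum $H$ such that:*

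*(a) $H$ contains $0$, the closed Siegel disk at $0$ if there is one, and a critical point $c\in J$. The map $f:H\to H$ is a homeomorphism, and $f^{q_m}\to\mathrm{id}$ uniformly on $H$.*

*(b) $H\cap J$ is $\lambda$-porous at each of its points that is not a Cremer fixed point. In particular, $H\cap J$ and the closure of the orbit of $c$ have zero area.*

**Corollary.**

1. *For every irrational $\theta$, the post-critical set of $P_\theta$ is $\lambda(2)$-porous at every point other than $0$.*
2. *The boundary of every Siegel disk of every polynomial of degree at least two has zero area.*
3. *Every irrationally indifferent fixed point of such a polynomial has a Mother Hedgehog.*
4. *If a fixed Siegel disk of such a polynomial has a rotation number of Herman type, its boundary contains a critical point.*

Thus, for polynomials, we remove all restrictions on the rotation number and the degree from [C1, Theorem A]. We do not treat the non-polynomial Inou–Shishikura maps. Porosity cannot hold at all small scales, because the post-critical set can have Hausdorff dimension two [CDY]. For germs, hedgehogs can have positive area [Bi].

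**Results used.** Besides classical function theory and dynamics, we use the following.

**(A)** Let $\theta$ have bounded type. The Siegel disk $Z$ is then a Jordan domain with a critical point on its boundary (Shishikura; Zhang [Zh]). For fixed $d$ and $\theta$, both $\partial Z$ and the conformal radius of $Z$ depend continuously on $f$. If $\partial Z$ moves holomorphically in a family, the logarithm of the conformal radius is harmonic (Sullivan). See [BCR, §§1.1, 2.1].

We call $f$ *Zakeri* if all its finite critical points lie on $\partial Z$. We call $\theta$ *eventually golden* if its partial quotients $a_m$ are eventually $1$.

**(B)** ([DL, Theorem 1.3] for $d=2$; [DLZ, Theorem A] for $d\ge3$.) If $f$ is Zakeri and $\theta$ is eventually golden, the pseudo-Siegel disk $\widehat Z\supset\overline Z$ is a closed $K(d)$-quasidisk.

We also use one feature of the construction of $\widehat Z$ that is not repeated in those two statements: *the critical values of $f$ lie on $\partial\widehat Z$*. Indeed, $\widehat Z$ is obtained from $\overline Z$ by filling truncated, almost invariant parabolic fjords of the closest return maps $f^q$. The base of such a fjord stays more than one $f^q$-step away from the critical points of $f^q$ on $\partial Z$. Every critical value of $f$ is the $f^q$-image of such a point, so no fjord covers it.

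**Method.** No renormalization operator is used. Section 2 proves a quantitative form of Fatou's principle that each petal needs a critical value. Section 3 turns (B) into a holomorphic inequality and extends it to all polynomials by a maximum principle in parameter space. That step is inspired by the reduction in [BCR] for the conformal radius. Section 4 constructs $H$, and Section 5 proves porosity.

**Notation.** Put
$$h_m=f^{q_m},\qquad X_m=h_m-\mathrm{id},\qquad \beta_m=q_m\theta-p_m,\qquad \omega=e^{2\pi i\theta}.$$
Constants $C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d$ unless stated otherwise.

A *crosscut* of a closed Jordan disk $\overline Z$ is an open arc $\kappa\subset\mathbb C\setminus\overline Z$ with distinct endpoints on $\partial Z$. The bounded component of $\mathbb C\setminus(\overline Z\cup\kappa)$ is its *pocket*. The arc of $\partial Z$ bounding the pocket is its *base*.

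## 2. Counting critical values

Given a finite set $S$ and $M\ge1$, call $D(w,r)$ *$M$-essential* if $\operatorname{diam}(S\cap D(w,Mr))\ge r/M$. The next lemma is a standard net argument, in the spirit of [BS].

**Lemma 1.** *Let $r$ be 1-Lipschitz and positive on $E$, and let $D(w,r(w))$ be $M$-essential for all $w\in E$. Then $E$ is covered by at most $C(M)\#S$ disks $D(w_i,r(w_i)/10)$ with $w_i\in E$, whose doubles have bounded overlap.*

*Proof.* Choose maximal $2^k$-separated sets $N_k\subset S$, $k\in\mathbb Z$, with $N_{k+1}\subset N_k$. Put $l(s)=\sup\{k:s\in N_k\}$.

Let $w\in E$ and $r=r(w)$, and take $k$ with $r/8M\le2^k<r/4M$. Then $D(w,2Mr)$ contains two points of $N_k$. One of them, $s$, satisfies $r/8M\le2^{l(s)}\le4Mr$. Charge $w$ to $s$.

In a disjoint family of disks $D(w,r(w)/30)$, at most $C(M)$ centres are charged to each $s$. A maximal such family gives the required cover. ∎

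**Lemma 2.** *There are absolute constants $\varepsilon_0,C>0$ with the following property. Let $F$ be a nonlinear polynomial with at most $Q$ distinct critical values, and let $X=F-\mathrm{id}$. Let $\tau(w)$ be the radius of the largest disk about $w$ on which $F$ is injective, and put*
$$E=\{w:\ \tau(w)>0,\ \ |X|\le\varepsilon_0\tau(w)\text{ on }D(w,\tau(w)/2)\}.$$
*Then for every $a>0$,*
$$\int_{E\cap\{a\le|X|/\tau\le ea\}}|X'/X|^2\,dA\le CQ .$$

*Proof.* Let $S$ be the set of critical values. We first show that, for suitable absolute $\varepsilon_0$ and $M$, the disk $D(w,\tau(w))$ is $M$-essential for every $w\in E$.

Otherwise, after rescaling, we get polynomials $F_n\to\mathrm{id}$ on $D(0,1/2)$, with $\tau(0)=1$, whose critical values accumulate in $\mathbb C$ on at most one point $x$. Take a circle $T$ about $0$ of radius $3$ or $4$, and a path from $D(0,1/4)$ to $T$, both avoiding $x$. Continue the inverse branch of $F_n$ that is close to the identity along this path and around $T$.

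By Koebe's theorem and the identity theorem, all these branches tend to the identity. Distinct inverse branches on a disk have disjoint images, so the continuation around $T$ closes up. Thus $F_n$ maps a Jordan curve close to $T$ bijectively onto $T$. By the argument principle it is injective on $D(0,2)$, a contradiction.

The function $\tau$ is 1-Lipschitz, so Lemma 1 applies. It gives a smooth compactly supported $\chi\ge0$, equal to $1$ near $E$ and supported in $\bigcup D(w_i,\tau(w_i)/5)$, with
$$\chi\le1,\qquad|\Delta\chi|\le C\tau^{-2},\qquad \int_{\operatorname{supp}\chi}\tau^{-2}\,dA\le CQ.$$
By Whitney regularization, choose a smooth $\tilde\tau\asymp\tau$ on $\{\tau>0\}$ with $|\nabla\tilde\tau|\le C$ and $|\nabla^2\tilde\tau|\le C/\tau$. Put $u=\log(|X|/\tilde\tau)$.

For $w\in\operatorname{supp}\chi$, Koebe's theorem gives $|X|\le C\tau(w)$ on $D(w,3\tau(w)/4)$. If also $w\notin E$, then $|X|>\varepsilon_0\tau(w)$ somewhere in $D(w,\tau(w)/2)$. Since $\log|X|$ is subharmonic, the mean of $|u|$ on this last disk is bounded. Hence $\int|u||\Delta\chi|\,dA\le CQ$.

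Given $s\in\mathbb R$, take a smooth convex $\psi$ with $\psi=0$ on $(-\infty,s-1]$, $0\le\psi'\le3$, and $\psi''\ge1$ on $[s,s+1]$. The function $\psi(u)$ is smooth, and integration by parts gives
$$\int\chi\,\psi''(u)|\nabla u|^2=\int(\psi(u)-\psi(0))\,\Delta\chi+\int\chi\,\psi'(u)\,\Delta\log\tilde\tau\le CQ.$$
Finally, $|X'/X|\le|\nabla u|+C/\tau$, and the domain of integration in the lemma is covered by boundedly many sets $\{s\le u\le s+1\}$. ∎

**Lemma 3.** *Let $Y\not\equiv0$ be holomorphic on $D(0,L)$, with $\int_{\{a\le|Y|\le ea\}}|Y'/Y|^2dA\le V$ for all $a>0$. Put $M(r)=\max_{|t|\le r}|Y(t)|$. Then $M(L/2)\le e^{C(V+1)}M(L/4)$.*

*Proof.* Let $a$ be a regular value of $|Y|$ between $M(L/4)$ and $M(L/2)$. The component of $\{|Y|<a\}$ containing $D(0,L/4)$ has a boundary curve meeting $D(0,L/2)$. This curve either approaches $|t|=L$ or, by the maximum principle, surrounds $D(0,L/4)$. So its length is at least $L/2$.

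Put $N=\log(M(L/2)/M(L/4))$. The coarea formula and the Cauchy–Schwarz inequality give $NL/2\le(\pi L^2(N+1)V)^{1/2}$. ∎

## 3. A derivative bound

**Proposition 4.** *There are $C_0\ge1$ and $\delta>0$, depending only on $d$, such that for every polynomial of degree $d$ with eventually golden $\theta$, every $m\ge5$ and every $y\in\overline Z$,*
$$|h_i'(y+tX_m(y))|\le C_0\qquad\text{for }|t|\le\delta,\ i\in\{m,m+1\}.\tag{$\star$}$$

### 3.1. Zakeri polynomials

Let $f$ be Zakeri. Put
$$g=(f|_{\overline Z})^{-1},\qquad q=q_m,\qquad q'=q_{m+1},\qquad n=4q'.$$
Let $S=\{f^j(c):f'(c)=0,\ 1\le j\le n\}\subset\partial Z$.

Quasidisks are linearly locally connected. So (B) gives $A=A(d)$ with two properties:

- Any $y,y'\in\widehat Z$ are joined in $\widehat Z$ by an arc of diameter at most $A|y-y'|$.
- Any point outside $\widehat Z\cup D(a,Ar)$ is joined to $\infty$ outside $\widehat Z\cup D(a,r)$.

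We also use the standard distortion estimates in bounded degree. Let $P$ be a polynomial, and let $W$ be a component of $P^{-1}D(a,r)$ on which $P$ has degree at most $N$. Let $W'\subset W$ be a component of $P^{-1}D(a,\varepsilon r)$, where $\varepsilon\le1/2$.

- **(D1)** The ratio $\operatorname{diam}W'/\operatorname{dist}(W',\partial W)$ is bounded by a function of $N$ and $\varepsilon$ that tends to $0$ with $\varepsilon$.
- **(D2)** For $x\in W'$, the component of $P^{-1}D(P(x),\varepsilon'r)$ containing $x$ contains $D(x,\operatorname{diam}W'/C(N,\varepsilon'))$.

**Lemma 5.** *(i) For each $N$ there is $\varepsilon=\varepsilon(N,d)>0$ with the following property. If $y\in\overline Z$ and the component $W$ of $f^{-j}D(y,r)$ containing $g^j(y)$ has degree at most $N$, then $g^j(\overline Z\cap D(y,\varepsilon r))\subset W$.*

*(ii) If $w\in\mathbb C$ lies on a hyperbolic geodesic of $\widehat{\mathbb C}\setminus\overline Z$ joining two points of $S$, then $\operatorname{dist}(w,\overline Z)\gtrsim\operatorname{dist}(w,S)$.*

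*Proof.* (i) The interior of $\widehat Z$ contains no critical value. So $g$ extends continuously to $\widehat Z$ as a branch of $f^{-1}$. Let $W_i(s)$ be the component of $f^{-i}D(y,sr)$ containing $g^i(y)$.

Suppose that $y'\in\overline Z$ and $g^i(y')\in W_i(s)$. Join $g^i(y)$ to $g^i(y')$ by a short arc in $\widehat Z$. If $s'\le1$ and $s/s'$ is small enough, this arc lies in $W_i(s')$ by (D1). Hence $g^{i+1}(y')\in W_{i+1}(s')$. If $f$ is injective on $W_{i+1}(1)$, this improves to $g^{i+1}(y')\in W_{i+1}(s)$. At most $\log_2N$ steps are not injective, so the total loss is bounded.

(ii) Put $R=\operatorname{dist}(w,S)$. We claim that, for small $\varepsilon=\varepsilon(d)$, the base of any crosscut $\kappa\subset D(w,\varepsilon R)$ misses $S$.

All branches of $f^{-j}$, $j\le n$, are univalent on $D(w,R)$. Suppose inductively that $j<n$ and that one of them maps $\kappa$ to a crosscut $\kappa_j$ whose base is the $g^j$-image of the base of $\kappa$. By Koebe's theorem, $\kappa_j$ lies in a disk $D(a,s)$ such that $D(a,2As)$ contains no critical value of $f$.

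If a critical value $v$ lay in the base of $\kappa_j$, the points outside $\widehat Z$ near $v$ would lie in the pocket. But these points are joined to $\infty$ outside $\overline Z\cup\kappa_j$. So the closed pocket contains no critical value, and $g$ extends over it and produces $\kappa_{j+1}$. This proves the claim.

Now let $x,x'$ be the ends of the geodesic. Both arcs of $\partial Z\setminus\{x,x'\}$ have harmonic measure $1/2$ at $w$. If $\operatorname{dist}(w,\overline Z)/R$ were very small, Beurling's estimate would make both arcs accessible from $w$ within $D(w,\varepsilon R)\setminus\overline Z$. This would give a crosscut in that disk whose base contains $x$ or $x'$, contrary to the claim. ∎

Let $r(w)$ be the least radius such that $\overline D(w,r(w))$ contains two points $f^i(c)$, $f^j(c)$, with $1\le i<j\le n$ and the same critical point $c$. The function $r$ is positive and 1-Lipschitz. The open disk $D(w,r(w))$ contains at most $d-1$ points of $S$, and its pullbacks by $f^j$, $j\le n$, have bounded degree.

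Fix an absolute constant $C_1$ such that $\mathcal B=D(0,C_1\operatorname{diam}Z)$ contains every exterior geodesic over an arc of $\partial Z$ whose harmonic measure at $\infty$ is at most $1/4$.

**Lemma 6.** *There is $M=M(d)$ such that $D(w,r(w))$ is $M$-essential for all $w\in\mathcal B$.*

*Proof.* Write $r=r(w)$, so that $r\lesssim\operatorname{diam}Z$. Suppose that $M$ is large and $S\cap D(w,Mr)$ has diameter less than $r/M$. Choose $c$ and $1\le i<j$, with $j$ minimal, such that $x=f^i(c)$ and $f^j(c)$ belong to this cluster. By minimality, pullbacks of $D(x,2r)$ up to time $j$ have bounded degree.

Let $U(t)$ and $V(t)$ be the components of $f^{-i}D(x,t)$ and $f^{-j}D(x,t)$ containing $c$. By Lemma 5(i) there are $\varepsilon\asymp1$, $t_0\asymp r/M$ and $t_1\asymp r$ such that, for $t_0\le t\le t_1$, the disk $D(x,\varepsilon t)$ contains the cluster but not all of $\overline Z$, and
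$$g^i(\overline Z\cap D(x,\varepsilon t))\subset U(t),\qquad g^j(\overline Z\cap D(x,\varepsilon t))\subset V(t).$$
In particular $f^{j-i}(c)\in U(t)$. So $f^{j-i}:V(t)\to U(t)$ is proper, of degree at least $2$.

We cannot have $\overline{U(t)}\subset V(t)$, because $c$ is in the Julia set. Nor can we have $V(t)\subset U(\varepsilon t/2)$. In that case $g^{j-i}$ would map $\overline Z\cap D(x,\varepsilon t)$ into $D(x,\varepsilon t/2)$, whereas $\overline Z$ is connected and all its points are recurrent.

By (D2), these domains contain disks about $c$ of size comparable to their diameters, and $\operatorname{diam}U(\varepsilon t/2)\asymp\operatorname{diam}U(t)$. Therefore $\operatorname{diam}U(t)\asymp\operatorname{diam}V(t)$. Consequently the annuli $U(t_1)\setminus\overline{U(t_0)}$ and $V(t_1)\setminus\overline{V(t_0)}$ have moduli differing by $O(1)$.

These moduli are $\mu/k$ and $\mu/k'$, where $\mu=\frac1{2\pi}\log(t_1/t_0)$, the degree $k$ is bounded, and $k'\ge2k$. So $\mu$ is bounded, and hence so is $M$. ∎

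**A good arc.** Fix a critical point $c$ and put $x_k=f^k(c)$. The arcs $I_k=[x_k,x_{k+q}]\subset\partial Z$ of rotation length $|\beta_m|$, for $q'<k\le2q'$, have disjoint interiors. Discard the at most four of them whose harmonic measure at $\infty$ exceeds $1/4$. Over each remaining arc, join consecutive points of $S$ by exterior geodesics.

Cut each geodesic successively into subarcs, running from a point $w$ to the first exit from $D(w,r(w)/4)$. The last subarc may be incomplete. We claim that there are $O(n)$ subarcs in all.

There are $O(n)$ incomplete subarcs. A complete one has a portion of length $\gtrsim r(w)$ at distance $\gtrsim r(w)$ from $S$. By Lemma 5(ii), this portion has hyperbolic length $\gtrsim1$ and lies in
$$\{w\in\mathcal B:\operatorname{dist}(w,\overline Z)\ge r(w)/C\}.$$
By Lemmas 1 and 6, this set is covered by $O(n)$ hyperbolic unit disks. Our geodesics bound disjoint half-planes, so each unit disk meets boundedly many of them, each in length at most $2$. The claim follows.

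Hence, for some $k$, the chain $\gamma$ of geodesics over $I_k$ consists of $O(1)$ subarcs. This averaging replaces the choice of a shortest interval in the Herman–Świątek argument for circle maps.

**Pulling back.** The interior of the base of each geodesic misses $S$. So for $j\le n$, the branch $g^j$ extends continuously over the closed pockets. Thus $\gamma_j=g^j(\gamma)$ is a chain of crosscuts whose bases make up $g^j(I_k)$.

For $y\in\gamma$, let $W_j(y)$ be the component of $f^{-j}D(y,r(y)/8)$ containing $g^j(y)$. Apply (D2) on each subarc and compare at the junctions. We obtain numbers $s_j$ such that, for all $y\in\gamma$,
$$\operatorname{diam}\gamma_j\lesssim s_j,\qquad D(g^j(y),s_j/C)\subset W_j(y),\qquad\operatorname{diam}W_j(y)\le s_j.\tag{3.1}$$

For $p\in\{q,q'\}$, the chain $\gamma_p$ contains two points $x_a\ne x_b$ with $1\le a,b\le n$ and $x_a\in\gamma$. For $p=q$, take $x_k$ and $x_{k-q}$. For $p=q'$, take $x_{k+q}$ and $x_{k-q'}$, using $x_{k+q+q'}\in I_k\cap S$.

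Since $|x_a-x_b|\ge r(x_a)$, we have $g^j(x_b)\notin W_j(x_a)$. Both $g^j(x_a)$ and $g^j(x_b)$ lie on $\gamma_{j+p}$. So (3.1) gives $s_j\lesssim s_{j+p}$ whenever $j+p\le n$.

Now let $q'\le j<3q'$ and $w=g^j(y)\in\gamma_j$. Since $f^p(W_j(y))=W_{j-p}(y)$, Cauchy's estimate gives $|(f^p)'|\lesssim1$ on $D(w,s_j/2C)$. The chains $\gamma_j$ and $\gamma_{j-q}$ share an endpoint, so $|X_m(w)|\lesssim s_j$. Hence $(\star)$ holds at $w$.

The arcs $g^j(I_k)$, $q'\le j<3q'$, cover $\partial Z$. So $\overline Z$ misses the unbounded component of the complement of $\bigcup\gamma_j$. The expression $h_i'(y+tX_m(y))$ is a polynomial in $y$, and the maximum principle gives $(\star)$ on $\overline Z$.

### 3.2. All polynomials

Fix $\theta$. For $u\in(\mathbb C^*)^{d-1}$, define $f_u$ by $f_u(0)=0$ and $f_u'(z)=\omega\prod_l(1-u_lz)$. Its critical points are $c_l=1/u_l$. Let $\operatorname{rad}(u)$ be the conformal radius of its Siegel disk $Z_u$. Then $\operatorname{rad}(au)=\operatorname{rad}(u)/|a|$.

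The inequality $(\star)$ is invariant under scaling, so we work on $\mathcal A=\{\operatorname{rad}=1\}$. This set is closed in $(\mathbb C^*)^{d-1}$, and $|u_l|\le4$ on it.

Let $\psi_u:\mathbb D\to Z_u$ be the linearization with $\psi_u'(0)=1$. Fix $m,i,t$ and $\zeta\in\mathbb D$. Let $\Phi(u)$ be the value of $h_i'(y+tX_m(y))$ at $y=\psi_u(\zeta)$. The maps $\psi_u$ form a normal family, and their Taylor coefficients are polynomials in $u$. So $\Phi$ is bounded and continuous on $\mathcal A$, and holomorphic along holomorphic disks in $\mathcal A$. We may assume that $\Phi\not\equiv0$.

For $\eta>0$, the function
$$\varphi(u)=\log|\Phi(u)|+\eta\sum_l\log|u_l|+\eta\|u\|^2$$
attains its maximum on $\mathcal A$ at some $u^0$. It suffices to show that $f_{u^0}$ is Zakeri. Indeed, §3.1 then gives $\varphi\le\log C_0+C\eta$ on $\mathcal A$, and we let $\eta\to0$.

Suppose that $f_{u^0}$ is not Zakeri. By (A), some critical point stays off $\partial Z_u$ throughout a closed ball $B\subset(\mathbb C^*)^{d-1}$ about $u^0$. Put
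$$\varphi_1=\varphi-\tfrac\eta2\|u-u^0\|^2,\qquad b=\sup_{\mathcal A\cap\partial B}\varphi_1<\varphi_1(u^0).$$
Consider the irreducible, scaling-invariant subvarieties $W\subset(\mathbb C^*)^{d-1}$ such that

1. $\varphi_1>b$ somewhere on $W\cap\mathcal A\cap B$;
2. fewer than $\dim W$ indices $l$ satisfy $c_l\in\partial Z_u$ for some $u\in W\cap B$.

The whole space qualifies. Take $W$ of least dimension. By (A), $\dim W\ge2$. Let $u^1$ maximize $\varphi_1$ on $W\cap\mathcal A\cap B$. It is interior to $B$. Choose $l$ with $c_l\in\partial Z_{u^1}$.

Suppose that $c_l$ is preperiodic at points of $W$ arbitrarily close to $u^1$. After rescaling, one such point lies in $\mathcal A\cap B$ and has $\varphi_1>b$. Its preperiodicity relation fails at $u^1$, so the relation defines a hypersurface in $W$. The component through that point satisfies condition 1. It also satisfies condition 2, because the index $l$ is lost. This contradicts minimality.

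Thus the orbit of $c_l$ moves holomorphically near $u^1$ in $W$. Take a small holomorphic disk $u(s)$ in $W$, with $u(0)=u^1$, not contained in $\mathbb Cu^1$. By the $\lambda$-lemma the motion extends to $\partial Z_{u^1}$. It produces Jordan curves that surround $0$, contain $c_l$, and are mapped homeomorphically onto themselves. These curves are therefore $\partial Z_{u(s)}$.

By (A), $\log\operatorname{rad}(u(s))=\operatorname{Re}k(s)$ with $k$ holomorphic and $k(0)=0$. Then $e^{k(s)}u(s)$ is a nonconstant holomorphic disk in $W\cap\mathcal A$ through $u^1$. Along it, $\varphi_1$ is the sum of a subharmonic function and $\frac\eta2\|u\|^2$, so it has no local maximum. This contradiction proves Proposition 4. ∎

## 4. The set $H$ and part (a)

Now let $\theta$ be any irrational number. Choose eventually golden numbers $\theta_\nu\to\theta$, and let $Z_\nu$ be the Siegel disk of $f_\nu=e^{2\pi i(\theta_\nu-\theta)}f$. After passing to a subsequence, let $H$ be the Hausdorff limit of $\overline{Z_\nu}$.

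Then $H$ is a continuum containing $0$ and a critical point, and $f(H)=H$. For fixed $m$, the number $q_m$ is the same for $\theta_\nu$ and $\theta$ when $\nu$ is large. So $(\star)$ holds for $f$ at every $y\in H$.

*The maps $X_m|_H$, $m\ge5$, are uniformly Lipschitz.* Indeed, if $|y-y'|\le\delta\max(|X_m(y)|,|X_m(y')|)$, this follows from $(\star)$. Otherwise $|X_m(y)-X_m(y')|\le2|y-y'|/\delta$.

Let $Y$ be a uniform limit of a subsequence of $X_m|_H$. If $Y(y)\ne0$, then by $(\star)$ the corresponding maps $h_m$ are bounded near $y$, so $y\notin J$. Thus $Y=0$ on $H\cap J$.

The map $\mathrm{id}+Y$ sends $H$ onto $H$. So each point of $H\setminus J$ is a limit point of a bounded orbit in the Fatou set. Such a point is an attracting periodic point or lies in a periodic Siegel disk. An attracting point would then be isolated in $H$, which is impossible.

Suppose that $H$ meets a Siegel disk $U$. As $H$ is connected, invariant and not contained in $U$, it contains all the invariant circles of $U$ beyond the meeting point. Hence $\partial U\subset H\cap J$, and $Y=0$ on $H\cap U$ by the maximum principle. If $0\in U$, the same argument gives $\overline U\subset H$.

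We conclude that $h_m\to\mathrm{id}$ uniformly on $H$. So $f|_H$ is injective, and hence a homeomorphism. Siegel disks contain no critical point, so the critical points in $H$ lie in $J$. This proves (a).

Finally, *every periodic point $p\in H\cap J$ is a Cremer fixed point.* Its period divides all large $q_m$, so it is $1$. If $p$ were repelling or parabolic, every nearby point of $H$ would converge to $p$ under $f$ or under $(f|_H)^{-1}$. This contradicts $h_m^{\pm1}\to\mathrm{id}$ on $H$.

## 5. Porosity

Let $\Delta$ be the Siegel disk at $0$, which is empty in the Cremer case. Part (b), with $\lambda=\min(\varepsilon,1/26)$, follows from the next proposition.

**Proposition 7.** *There is $\varepsilon=\varepsilon(d)>0$ such that, for every nonperiodic $z\in H\cap J$, either $H$ is $\varepsilon$-porous at $z$ or $\mathbb C\setminus\Delta$ is $\frac1{26}$-porous at $z$.*

Assume that $H$ is not $\varepsilon$-porous at $z$. We write $o(1)$ for a quantity whose upper limit in modulus, as $m\to\infty$, tends to $0$ with $\varepsilon$, uniformly in $f$ and $z$. To prove such an estimate by contradiction, we take a *sequence of data* $(f,H,z,m)$ with $\varepsilon\to0$ and with each $m$ as large as we please. Along such a sequence, magnifications of $H$ at $z$ at sufficiently small scales converge to $\mathbb C$.

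Put $z_k=f^k(z)$, $\rho_m=|X_m(z)|>0$ and $B_L=D(z,L\rho_m)$. Here $L\ge1$ is arbitrary but fixed, and $o(1)$ may depend on it. We use the coordinate $t$ given by $w=z+tX_m(z)$.

### Step 1. The returns are almost translations

Let $R_m$ be the largest radius such that $|h_m'|<2C_0$ on $D(z,R_m)$. Then $R_m\ge\delta\rho_m$, and $R_m\to0$ because $z\in J$. We claim that
$$\sup_{y\in H}\frac{|X_m(y)|}{R_m+|y-z|}=o(1).\tag{5.1}$$

Otherwise, choose a sequence of data and points $y$ at which the ratio is bounded below. Rescale at $z$ by $r=R_m+|y-z|$. This scale is small, since $X_m\to0$ on $H$. Along a subsequence, the rescaled maps $X_m|_H$ converge to a Lipschitz function $Y\not\equiv0$ on $\mathbb C$.

Near any point where $Y\ne0$, the inequality $(\star)$ gives $|h_m'|\le C_0$, so $Y$ is holomorphic there. By Radó's theorem $Y$ is entire. It is therefore affine and has at most one zero. So $|h_m'|\le C_0$ on the circle about $z$ of radius $2r$ or $3r$, and hence inside it. This contradicts $R_m\le r$ and proves (5.1).

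By (5.1) and the density of $H$, we have $X_m=o(R_m)$ on $D(z,R_m)$. Hence
$$\rho_m=o(R_m),\qquad h_m'=1+o(1)\ \text{ on }D(z,R_m/2).\tag{5.2}$$
In particular, every $f^k$ with $k\le q_m$ is injective on $D(z,R_m/2)$, and $X_m=(1+o(1))X_m(z)$ on $B_L$.

The disks $D(y,\delta|X_m(y)|)$, $y\in H$, therefore cover $B_L$. So $(\star)$ with $i=m+1$ gives $\rho_m=o(R_{m+1})$.

### Step 2. Cycles enclosing no nonzero fixed point

Call $n>m$ *admissible* if $\rho_{n-1}\ge\rho_m/2$ and $\rho_n\le2\rho_m$. Then $\rho_m=o(R_n)$. By Koebe's theorem, uniformly for $k\le q_n$ and $w,w'\in B_L$,
$$f^k(w)-f^k(w')=(1+o(1))\,(f^k)'(z)\,(w-w').\tag{5.3}$$
Consequently, for any iterate $P$ of $f$ such that $w$ and $P(w)$ lie in $B_L$,
$$(P-\mathrm{id})(f^k(w))=(1+o(1))\,(f^k)'(z)\,(P-\mathrm{id})(w).\tag{5.4}$$

For $w\in H\cap B_L$, consider the segments $\alpha=[w,h_m(w)]$ and $\alpha'=[w,h_n(w)]$. The chain
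$$\Gamma_n(w)=\sum_{0\le k<q_n}f^k(\alpha)-\sum_{0\le k<q_m}f^k(\alpha')$$
is a cycle, because its boundary telescopes.

**Lemma 8.** *Far enough along any sequence of data, with $n$ admissible:*

*(i) Every zero $\sigma\ne0$ of $X_m$ has index $0$ with respect to $\Gamma_n(w)$.*

*(ii) The same holds for $X_n$, provided that $\rho_n/\rho_m\to0$ and that suitable multiples of $X_n$ converge, in the coordinate $t$, to an entire function with no zero on the limit of $\alpha$.*

*Proof.* Let $P=h_m$ in case (i) and $P=h_n$ in case (ii). By (5.4), the segments $\alpha$ and $\alpha'$ have a neighbourhood of definite size in the coordinate $t$ whose images under $f^k$, $k\le q_n$, contain no fixed point of $P$. Suppose that a fixed point $\sigma\ne0$ has nonzero index.

Keeping $m$ and $n$ fixed, replace $f$ and $H$ by $f_\nu$ and $\overline Z=\overline{Z_\nu}$, with $\nu$ very large. The estimates at levels $m$ and $n$ persist, and $\sigma$ moves slightly. Now $\sigma\notin\overline Z$, since $f$ is an irrational rotation there.

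Move $w$ slightly into $\overline Z$. Replace $\alpha$ and $\alpha'$ by nearby polygonal paths with vertices in $\overline Z$ and sides of length $o(\rho_m)$. The index is unchanged.

We claim that, for $x$ in a bounded range of $t$ and $k\le q_n$,
$$f^k(x)\in\overline Z\iff x\in\overline Z.$$
Indeed, if $f^k(x)\in\overline Z$, then $h_n(x)=h_n(y)$ for some $y\in\overline Z$. By (5.1) at level $n$, $|y-z|=o(R_n)$. So $x=y$ by injectivity.

Thus $f^k$ maps crosscuts in this range to crosscuts. It is injective on the boundary of each such pocket, so it maps the pocket conformally onto the pocket of the image.

The cycle $\Gamma_n(w)$ lies in $\overline Z$, except for crosscuts $f^k(\kappa)$, where $\kappa\subset\alpha\cup\alpha'$ has length $o(\rho_m)$. Only finitely many of these leave a simply connected neighbourhood of $\overline Z$ that avoids $\sigma$. Replacing those by their bases makes the index zero. So $\sigma$ lies in the pocket of some $f^k(\kappa)$. Hence the pocket of $\kappa'=h_n(\kappa)$ contains the point $f^{q_n-k}(\sigma)$, which is fixed by $P$.

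The crosscut $\kappa'$ has diameter $o(\rho_m)$. There is $j$ such that $\kappa',\dots,P^j(\kappa')$ stay in a bounded range of $t$, and $P^j(\kappa')$ and $\kappa'$ have disjoint closures. In case (i), take $j=1$. In case (ii), $P-\mathrm{id}$ is small and has nearly constant direction and modulus on a $t$-disk of definite size around $\kappa'$. We then iterate until $\kappa'$ has moved a definite fraction of the radius of that disk.

The pockets of $\kappa'$ and $P^j(\kappa')$ contain the same fixed point. So their bases are strictly nested. This is impossible, since $P^j$ acts on $\partial Z$ as a rotation and maps one base onto the other. ∎

### Step 3. Comparison with the rotation

By (5.3) and (5.4),
$$\oint_{\Gamma_n(z)}\frac{dw}{X_m(w)}=q_n\Big(1-\frac{q_m}{q_n}\,\frac{X_n(z)}{X_m(z)}+o(1)\Big).\tag{5.5}$$
Let $n$ be the least index greater than $m$ with $\rho_n\le\rho_m/2$. It is admissible, and (5.5) is nonzero. By Lemma 8(i) and the residue theorem, $\Gamma=\Gamma_n(z)$ has nonzero index about $0$.

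So the component of $\mathbb C\setminus\Gamma$ containing $0$ is bounded and contains no other zero of $X_m$. Every quotient $(f^j-\mathrm{id})/X_m$ is holomorphic there. The maximum principle gives, for every $a\in\mathbb C$,
$$\Big|\frac{\omega^j-1}{\omega^{q_m}-1}-a\Big|\le\max_\Gamma\Big|\frac{f^j-\mathrm{id}}{X_m}-a\Big|.\tag{5.6}$$

Suppose that $j\le q_{m+1}$ and $z_j\in B_L$. Then $X_m(z_j)=(1+o(1))X_m(z)$, so $(f^j)'(z)=1+o(1)$ by (5.4). Combining (5.3), (5.4) and (5.6), we get
$$\frac{\omega^j-1}{\omega^{q_m}-1}=\frac{z_j-z}{X_m(z)}+o(1).\tag{5.7}$$
This has two consequences.

- The points $j\theta$, $0\le j<q_{m+1}$, are $|\beta_m|$-separated modulo $1$. So *only $O(L)$ indices $j<q_{m+1}$ satisfy $z_j\in B_L$.*
- We have $\rho_{m+1}\le2\rho_m$. Otherwise (5.7) at level $m+1$, with $j=q_m$, would have left side of modulus at least $1$ and right side of modulus at most $\frac12+o(1)$. So *$m+1$ is admissible.*

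### Step 4. The next displacement is almost constant

We show that
$$X_{m+1}=(1+o(1))\,X_{m+1}(z)\quad\text{on }B_L.\tag{5.8}$$
Suppose that this fails along a sequence of data. Since $X_{m+1}'=o(1)$ on $B_L$, we must have $\rho_{m+1}/\rho_m\to0$.

We apply Lemma 2 to $F=h_{m+1}$ and $X=X_{m+1}$. Write $q=q_{m+1}$ and $s_k=|(f^k)'(z)|$. The map $F$ has at most $(d-1)q$ critical values. We repeatedly use the fact that univalent maps tending to the identity on a subdisk do so locally uniformly on the whole disk.

*The radii $\tau(z_k)$.* Step 1 and the maximality of $R_{m+1}$ give $R_{m+1}/2\le\tau(z)\le2R_{m+1}$. They also give $X=o(\tau(z))$ on $D(z,\tau(z)/2)$.

Let $k<q$. Conjugating by $f^k$, we see that $F$ is injective on $D(z_k,s_k\tau(z)/8)$ and that $X=o(s_k\tau(z))$ there.

Suppose that $\tau(z_k)\ge32s_k\tau(z)$. Then $F$ is close to the identity on $D(z_k,16s_k\tau(z))$. Conjugate by $f^{q-k}$, whose derivative at $z_k$ has modulus $(1+o(1))/s_k$. This shows that $F$ is injective on $D(z,\frac32\tau(z))$, which is false.

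Thus $\tau(z_k)\asymp s_k\tau(z)$. It follows that $f^k(B_L)$ lies in the set $E$ of Lemma 2, and that
$$\frac{|X|}{\tau}(f^k(w))\asymp\frac{|X(w)|}{\tau(z)}\qquad\text{for }w\in B_L,\ k<q.\tag{5.9}$$

*Overlap.* Suppose that $f^k(B_L)$ meets $f^{k'}(B_L)$, where $k<k'<q$. Evaluating $X_m$ at a common point gives $s_k=(1+o(1))s_{k'}$. So $|z_k-z_{k'}|\le3Ls_{k'}\rho_m$. Applying $f^{q-k'}$ gives $z_{q-(k'-k)}\in B_{6L}$. By Step 3, there are only $O(L)$ possible values of $k'-k$. So the sets $f^k(B_L)$ overlap with multiplicity $O(L)$.

*Compactness.* Let $Y_m(t)$ be the multiple of $X(z+tX_m(z))$ with maximum modulus $1$ on $|t|\le1$. By (5.4), the forms $d\log(X\circ f^k)$ and $d\log X$ differ by $o(1)\,dt$ on $B_L$.

Sum the integrals over the $q$ sets $f^k(B_L)$, use (5.9), the overlap bound and Lemma 2, and divide by $q$. For each $L$, far enough along the sequence, we obtain
$$\int_{\{|t|<L,\ a\le|Y_m|\le ea\}}|Y_m'/Y_m|^2\,dA\le CL\qquad\text{for all }a>0,$$
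with $C$ independent of $L$. Apply Lemma 3 for dyadic $L$. A subsequence of the $Y_m$ converges to an entire function $Y\not\equiv0$ of exponential type.

By (5.4) with $k=q_m$, we have $Y(t+1)=Y(t)$. So $Y$ is a Laurent polynomial in $e^{2\pi it}$.

*Winding.* Take a horizontal line on which $Y\ne0$, and let $N$ be the winding number of $Y$ over one period of this line. Choose points $w\in H$ whose $t$-coordinates converge to a point of the line. By (5.4),
$$\frac1{2\pi i}\oint_{\Gamma_{m+1}(w)}d\log\frac{X_{m+1}}{X_m}=q\,(N+o(1)).$$
The left side vanishes by Lemma 8, because the two simple zeros at $0$ cancel. So $N=0$ on every such line, and $Y$ is constant. This contradicts the failure of (5.8).

### Step 5. A disk inside the Siegel disk

By (5.8), (5.4) and (5.6),
$$X_{m+1}(z)/X_m(z)=(1+o(1))\,\beta_{m+1}/\beta_m.$$
Recall that $\beta_{m+1}/\beta_m<0$ and $|\beta_m|=a_{m+2}|\beta_{m+1}|+|\beta_{m+2}|$. Hence
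$$a_{m+2}\rho_{m+1}\le(1+o(1))\rho_m,\qquad\rho_{m+2}\le(\tfrac12+o(1))\rho_m.\tag{5.10}$$
Moreover, (5.5) is nonzero for $n=m+1$. So $\Gamma_{m+1}(z)$ has nonzero index about $0$.

Fix $\varepsilon$ small enough for the estimates below, and let $m$ be large. Put
$$\mathcal N_m(L)=\bigcup_{0\le k<q_{m+1}}f^k\big(\overline D(z,L\rho_m)\big).$$
The set $\mathcal N_m(10)$ contains $\Gamma_{m+1}(z)$. It avoids $0$, since $X_m\ne0$ on it. So the component $\Omega_m$ of its complement that contains $0$ is bounded.

Every $k<q_{m+3}$ can be written as
$$k=k'+bq_{m+1}+b'q_{m+2},\qquad 0\le k'<q_{m+1},\quad 0\le b\le a_{m+2},\quad 0\le b'\le a_{m+3}.$$
By (5.8) and (5.10), the map $h_{m+1}^b\circ h_{m+2}^{b'}$ sends $\overline D(z,10\rho_{m+2})$ into $D(z,(7+o(1))\rho_m)$. Hence
$$\mathcal N_{m+2}(10)\subset\mathcal N_m(8),\qquad\Omega_m\subset\Omega_{m+2}\subset\Omega_{m+4}\subset\cdots.$$

By (5.4), $|X_m|\le2\max_H|X_m|\le1$ on $\mathcal N_m(10)$. By the maximum principle, the same holds on $\Omega_m$. Since the domains increase, no point of $\Omega_m$ escapes to infinity. So $0$ is a Siegel point and $\Omega_m\subset\Delta$.

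Take $y\in\partial\Omega_m$, and write $y=f^k(x)$ with $k<q_{m+1}$ and $|x-z|\le10\rho_m$. We claim that the disk $D=D(y,|X_m(y)|)$ misses $\mathcal N_m(8)$.

Indeed, let $y'$ lie in both sets. Then $|X_m(y')|=(1+o(1))|X_m(y)|$. By (5.3) and (5.4), the set $\mathcal N_m(10)$ contains $D(y',\frac32|X_m(y')|)$. This disk is a neighbourhood of $y$, contradicting $y\in\partial\Omega_m$.

Since $D$ meets $\Omega_m$ and misses $\mathcal N_{m+2}(10)$, we get $D\subset\Omega_{m+2}\subset\Delta$. Apply $f^{q_{m+1}-k}$. It follows that $\Delta$ contains $h_{m+1}(D(x,0.9\rho_m))$. This set contains a disk of radius $\rho_m/2$ inside $D(z,13\rho_m)$.

This holds for all large $m$, and $\rho_m\to0$. Proposition 7 and the Theorem are proved. ∎

## 6. Proof of the Corollary

1. The unique critical point lies in the closed invariant set $H\cap J$. The other fixed point of $P_\theta$ is repelling.
2. Pass to an iterate, and use $\partial\Delta\subset H\cap J$.
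3. Let $\widehat H$ be the union of $H$ and its bounded complementary components. By the maximum principle, $f(\widehat H)\subset\widehat H$ and $h_m\to\mathrm{id}$ uniformly on $\widehat H$. So $f$ is a homeomorphism of $\widehat H$, and $c\in\partial\widehat H$. This is the existence part of [DLZ, Conjecture II]; we do not address uniqueness.
4. Herman [He] showed that if the rotation number is of Herman type and $f$ is injective on $\partial\Delta$, then $\partial\Delta$ contains a critical point. Injectivity follows from part (a). ∎
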